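\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath}
\usepackage[margin=2cm]{geometry}
\usepackage[colorlinks,linkcolor=black,urlcolor=black,citecolor=black]{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Fitt}{\operatorname{Fitt}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\length}{\operatorname{length}}

\begin{document}
\parindent=0pt
\addtolength{\parskip}{0.5\baselineskip}

\title{Strange varieties and Wahl's theorem\\ in positive characteristic}
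\author{Claude}
\date{Autonomous unpublished manuscript}
\pagestyle{plain}

\begin{abstract}
A projective variety is called strange if all its embedded tangent spaces pass through one point. Linear spaces are strange, and so are the smooth quadrics of odd dimension in characteristic $2$. It is known that there are no other smooth examples among curves (Lluis, Samuel), hypersurfaces (Kleiman--Piene) and complete intersections (Furukawa). We prove that there are no other smooth examples at all. More generally, we determine in every positive characteristic the smooth projective varieties $X$ with a very ample line bundle $L$ such that $H^0(X,T_X\otimes L^{-1})\ne 0$; over $\mathbb{C}$ this was done by Mori--Sumihiro and Wahl. We also give a sharp lower bound for the length of the singular scheme of a strange variety with isolated singularities.
\end{abstract}
\maketitle

\section{Preliminaries and the statement of the main results}

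\subsection{Strange varieties}\label{strange}
Throughout, $k$ is an algebraically closed field of characteristic $p>0$, and varieties over $k$ are reduced and irreducible. A closed subvariety $X\subseteq\PP^N$ of dimension $n\ge1$ is {\it strange} with {\it centre} $v\in\PP^N$ if $v$ lies on the embedded tangent space of $X$ at every smooth point.

Choose coordinates $x_0,\ldots,x_{N-1},y$ with $v=(0:\cdots:0:1)$. Let $R$ be the homogeneous coordinate ring of $X$ and let $K$ be the subfield of $\Frac R$ generated over $k$ by the $x_i$. Then $X$ is strange with centre $v$ if and only if $\partial/\partial y$ preserves the ideal of $X$. Equivalently, $y$ is not separably algebraic over $K$. If $y$ is transcendental over $K$, then $X$ is a cone with vertex $v$, and in characteristic zero this is the only possibility. In characteristic $p$ the projection of $X$ from $v$ may also be generically finite and inseparable.

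There are many strange varieties which are not cones, for instance the hypersurfaces
\begin{equation}\label{example}
y^q=f(x_0,\ldots,x_n),
\end{equation}
where $q>1$ is a power of $p$ and $f$ is a form of degree $q$ which is not a $p$th power. For $q=2$, $n$ odd and $f=x_0x_1+\cdots+x_{n-1}x_n$ this is the smooth quadric $Q^n$.

Smooth examples are much harder to come by. Lluis \cite{Ll} and Samuel \cite{Sa} proved that a smooth strange curve is a line or a conic in characteristic $2$. Kleiman and Piene \cite{KP} showed that a nonlinear smooth strange hypersurface is a quadric of odd dimension in characteristic $2$, and Furukawa \cite{Fu} extended this to complete intersections. These results leave open whether there is any other smooth strange variety.

\subsection{The connection with Wahl's theorem}\label{wahl}
Let $X\subseteq\PP^N$ be smooth. By the Euler sequence, a vector representing a point $v$ defines a nonzero section of $T_{\PP^N}(-1)|_X$. This section belongs to $T_X(-1)$ precisely when $X$ is strange with centre $v$. The question above is therefore part of the problem of describing the polarised varieties $(X,L)$ with
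\begin{equation}\label{W}
H^0(X,T_X\otimes L^{-1})\ne0.
\end{equation}
Over $\mathbb{C}$, Mori and Sumihiro \cite{MS} proved that a smooth projective variety with a nonzero vector field vanishing on an ample divisor is a projective space. Wahl \cite{Wa} then showed that the only pairs satisfying (\ref{W}) with $L$ ample are $(\PP^n,\OO(1))$ and $(\PP^1,\OO(2))$. He also observed that the odd-dimensional quadrics satisfy (\ref{W}) in characteristic $2$. Thus, unlike Mori's theorem on ample tangent bundles \cite{Mo}, the statement has to be modified in positive characteristic. The problem has been solved there for complete intersections with $L=\OO(1)$ by Furukawa \cite{Fu}, and recently for toric varieties by Fujino and Sato \cite{FS}.

\subsection{The statement of the main results}
Our first theorem completes the classification of smooth strange varieties.

\begin{Theorem}\label{main}
Let $X\subseteq\PP^N$ be a smooth strange variety of dimension $n\ge1$. Then either $X$ is a linear subspace, or $p=2$, $n$ is odd and $X$ is a quadric hypersurface in a linear subspace of dimension $n+1$.
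\end{Theorem}

We deduce it from a version of Wahl's theorem which applies, in particular, to all very ample line bundles.

\begin{Theorem}\label{main-wahl}
Let $X$ be a smooth projective variety of dimension $n\ge1$ and let $L$ be an ample, globally generated line bundle on $X$. Assume that the morphism given by $|L|$ is unramified outside a closed subset of codimension at least $2$. Then $H^0(X,T_X\otimes L^{-1})\ne0$ if and only if one of the following holds:
\begin{itemize}
\item[(1)] $(X,L)\cong(\PP^n,\OO(1))$;
\item[(2)] $(X,L)\cong(\PP^1,\OO(2))$;
\item[(3)] $p=2$, $n$ is odd and $(X,L)\cong(Q^n,\OO(1))$.
\end{itemize}
\end{Theorem}

The method also measures how singular a strange variety must be. If an $n$-dimensional variety $X$ has finitely many singular points, we write $\tau(X)$ for the length of the subscheme defined by the Fitting ideal $\Fitt_n(\Omega_X)$. For a hypersurface this is the sum of the Tjurina numbers. Put
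$$c(n,q)\,:=\,\frac{(q-1)^{n+1}+(-1)^n}{q}.$$
For $q\ge2$ this integer is positive, except that it vanishes when $q=2$ and $n$ is odd.

\begin{Theorem}\label{main-sing}
Let $X\subseteq\PP^N$ be a nonlinear strange variety of dimension $n$ and degree $d$ with centre $v$. Suppose that $X$ has finitely many singular points and that $v$ is not one of them. Then the projection of $X$ from $v$ is generically finite onto its image, of inseparable degree $q>1$, and
$$\tau(X)\,\ge\,d_v\cdot c(n,q),$$
where $d_v=d$ if $v\notin X$ and $d_v=d-1$ if $v\in X$.
\end{Theorem}

The bound is attained for all $n$ and $q$; see Remark~\ref{sharp}. At the end of the paper we apply Theorem~\ref{main} to projections, to dual varieties and to the extendability theorem of Zak and L'vovsky.

\subsection{Critical points on the quotient}
Here is the idea of the proofs. A strange variety $X$ which is not a cone is obtained from a variety $Y$ by extracting a $q$th root $y$ of a section $w$ of $\OO_Y(q)$. The singular points of $X$ over the smooth locus of $Y$ come from the zeros of the twisted $1$-form $dw$. If $q$ is the full inseparable degree of the projection, then $Y$ maps separably to $\PP^n$. Pulling back a general section of $\Omega_{\PP^n}(q)$ gives another twisted $1$-form on $Y$, which has isolated zeros as long as $c(n,q)>0$. Isolated zeros survive deformation, whereas the absence of zeros is an open condition. So $dw$ has to vanish somewhere. When $q=2$ and $n$ is odd, we look for isolated zeros among the differentials of suitable quadrics instead.

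Several ingredients are taken from earlier work. Describing a strange variety by equations in $y^p$ is standard; see \cite{BH, KP, Fu}. Passing from (\ref{W}) to a derivation of negative degree of the section ring is Wahl's approach \cite{Wa}. The exceptional behaviour of critical points in characteristic $2$ and odd dimension is familiar from Katz's work on Lefschetz pencils \cite{Ka}. The new step is the deformation of $dw$ on the quotient $Y$, which needs no information about the equations of $X$.

\section{The case of varieties with isolated singularities}

\subsection{}
We start with a standard form of the principle of conservation of number. By the {\it isolated zeros} of a section of a vector bundle we mean the union of the zero-dimensional connected components of its zero scheme.

\begin{Lemma}\label{persist}
Let $U$ and $B$ be smooth varieties, and let $(s_b)_{b\in B}$ be an algebraic family of sections of a vector bundle of rank $\dim U$ on $U$. If the isolated zeros of some $s_{b_0}$ have length $\ell$, then the isolated zeros of $s_b$ have length at least $\ell$ for general $b\in B$.
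\end{Lemma}
\begin{proof}
Let $Z\subseteq U\times B$ be the zero scheme of the family, and let $Z^\circ$ be the open subscheme on which $Z\to B$ is quasi-finite. The fibre of $Z^\circ$ over $b$ is the scheme of isolated zeros of $s_b$. Since $\dim Z^\circ\le\dim B$ and $Z^\circ$ is locally defined by $\dim U$ equations, $Z^\circ$ is Cohen--Macaulay of pure dimension $\dim B$ or empty. Hence it is flat over $B$. After base change to the henselisation of $B$ at $b_0$, it has an open and closed subscheme which is finite and flat of degree $\ell$. So its generic fibre has length at least $\ell$, and the same is then true of the general closed fibre.
\end{proof}

\subsection{}\label{setup}
Let $q>1$ be a power of $p$. Let $A=\bigoplus_{i\ge0}A_i$ be a finitely generated graded domain of dimension $n+1\ge2$ with $A_0=k$. Suppose we are given $x_0,\ldots,x_M\in A_1$ and $w\in A_q$, and assume that
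\begin{equation}\label{sep}
\Frac A\ \text{ is a finite separable extension of }\ K=k(x_0,\ldots,x_M).
\end{equation}
Put $Y=\Proj A$ and let $Y_0$ be the open subset where some $x_i$ is nonzero. The $x_i$ define a morphism $Y_0\to\PP^M$. We write $\bar Y$ for the closure of its image and set
$$m\,:=\,[\Frac A:K]\cdot\deg\bar Y.$$

Let $\WW_0\subset\Omega_A$ be the image of $H^0(\PP^M,\Omega_{\PP^M}(q))$. It consists of the forms $\sum g_i\,dx_i$, where the $g_i$ are homogeneous polynomials of degree $q-1$ in $x_0,\ldots,x_M$ satisfying $\sum x_ig_i=0$ identically. Put $\WW=k\,dw+\WW_0$. Since $p\mid q$, we have $dw=x_i^q\,d(w/x_i^q)$ wherever $x_i\neq 0$. Thus every $\alpha\in\WW$ defines a section of $\Omega_{Y_0}(q)$. We attach to $\alpha$ the closed subscheme
$$\Sigma(\alpha)\,:=\,\Proj\big(A/\Fitt_n(\Omega_A/A\alpha)\big)\,\subseteq\,Y.$$
Let $A_{(x_i)}$ be the degree zero part of $A[x_i^{-1}]$. Then $A[x_i^{-1}]=A_{(x_i)}[x_i^{\pm1}]$, and $dx_i$ generates a free direct summand of $(\Omega_A/A\alpha)[x_i^{-1}]$. It follows that on the chart $x_i\ne0$ the ideal of $\Sigma(\alpha)$ is $\Fitt_{n-1}$ of the quotient of $\Omega_Y$ by $\alpha/x_i^q$. In particular, on the smooth locus $Y_0^{\rm sm}$ of $Y_0$ the scheme $\Sigma(\alpha)$ is the zero scheme of $\alpha$.

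\begin{Proposition}\label{key}
Suppose that $\Sigma(dw)$ is finite. Then the following hold:
\begin{itemize}
\item[(1)] for every $\alpha\in\WW$, the isolated zeros of $\alpha$ on $Y_0^{\rm sm}$ have length at most $\length\Sigma(dw)$;
\item[(2)] $\length\Sigma(dw)\ge m\cdot c(n,q)$.
\end{itemize}
\end{Proposition}
\begin{proof}
Fitting ideals and $\Proj$ commute with base change. Hence the schemes $\Sigma(\beta)$ with $\beta\in\WW$ are the fibres of a closed subscheme of $Y\times\WW$, where $\WW$ is viewed as an affine space. This subscheme is projective over $\WW$ and its fibre over $dw$ is finite. So it is finite over a neighbourhood of $dw$, and the length of its fibres is upper semicontinuous there. Therefore
$$\length\Sigma(\beta)\le\length\Sigma(dw)\qquad\text{for general }\beta\in\WW.$$
On the other hand, Lemma~\ref{persist} shows that $\length\Sigma(\beta)$ is, for general $\beta$, at least the length of the isolated zeros of $\alpha$ on $Y_0^{\rm sm}$. This proves (1).

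For (2), take a linear projection $\PP^M\dashrightarrow\PP^n$ whose centre misses both $\bar Y$ and the tangent space of $\bar Y$ at some smooth point. It induces a finite separable morphism $\bar Y\to\PP^n$ of degree $\deg\bar Y$. By (\ref{sep}), the composite $\psi\colon Y_0\to\PP^n$ is finite and \'etale of degree $m$ over a dense open subset $V\subseteq\PP^n$.

As $q\ge2$, the bundle $\Omega_{\PP^n}(q)$ is globally generated. A dimension count shows that the zero scheme of a general section $\eta$ of this bundle is finite and contained in $V$. Its length is the top Chern number of the bundle. By the Euler sequence this is the coefficient of $h^n$ in $(1+(q-1)h)^{n+1}/(1+qh)$, namely
$$\sum_{i=0}^n\binom{n+1}{i}(q-1)^i(-q)^{n-i}\,=\,c(n,q).$$
The form $\psi^*\eta$ belongs to $\WW_0$, and its zero scheme in $\psi^{-1}(V)\subseteq Y_0^{\rm sm}$ is finite of length $m\cdot c(n,q)$. Now (2) follows from (1).
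\end{proof}

\subsection{}\label{root}
Consider the graded ring $R=A[y]/(y^q-w)$, where $\deg y=1$. As $d(y^q)=0$, we have
$$\Omega_R\,\cong\,\big((\Omega_A/A\,dw)\otimes_AR\big)\oplus R\,dy,$$
and therefore
\begin{equation}\label{fitt}
\Fitt_{n+1}(\Omega_R)\,=\,\Fitt_n(\Omega_A/A\,dw)\cdot R.
\end{equation}
The morphism $\Spec R\to\Spec A$ is a homeomorphism and is finite and flat of degree $q$.

\begin{proof}[Proof of Theorem~\ref{main-sing}]
We use the notation of Subsection~\ref{strange}. A cone which is smooth at its vertex is linear, so $y$ is algebraic over $K$. As $X$ is strange, the inseparable degree $q$ of $y$ over $K$ is greater than $1$. Put $w=y^q$ and $A=k[x_0,\ldots,x_{N-1},w]\subset R$. The field $\Frac A=K(w)$ is separable over $K$, so (\ref{sep}) holds. The elements $1,y,\ldots,y^{q-1}$ are linearly independent over $K(w)$, and they generate $R$ as an $A$-module. Hence $R=A[y]/(y^q-w)$.

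The punctured affine cone over $X$ is locally the product of $X$ and $\mathbb{G}_m$. So the homogeneous ideal $\Fitt_{n+1}(\Omega_R)$ defines the same subscheme of $X$ as $\Fitt_n(\Omega_X)$. This subscheme is finite and lies in $X\setminus\{v\}$, which is finite and flat of degree $q$ over $Y_0$. By (\ref{fitt}), the scheme $\Sigma(dw)$ is finite and contained in $Y_0$, and
$$\tau(X)\,=\,q\cdot\length\Sigma(dw)\,\ge\,qm\cdot c(n,q),$$
where the inequality is Proposition~\ref{key}(2). Finally, $qm$ is the product of the degree of the projection from $v$ and the degree of its image. This product equals $d-\operatorname{mult}_vX=d_v$.
\end{proof}

\section{The case of smooth varieties}

\subsection{}\label{deriv}
The pairs listed in Theorem~\ref{main-wahl} satisfy (\ref{W}), as noted in Subsection~\ref{wahl}. From now on let $(X,L)$ satisfy the assumptions of that theorem together with (\ref{W}). If $X$ is a curve of genus $g$, then $0<\deg L\le2-2g$, and we are in case (1) or (2). So we assume that $n\ge2$.

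Let $R=\bigoplus_{i\ge0}H^0(X,L^i)$ and $F=\Frac R$. The ring $R$ is a normal domain of dimension $n+1$, finite over its subalgebra $k[R_1]$. The complement $\hat X$ of the vertex in $\Spec R$ is a $\mathbb{G}_m$-torsor over $X$, and hence is smooth. Let $\varphi\colon X\to\PP$ be the finite morphism given by $|L|$, where $\PP$ is the space of lines in $R_1^*$. The morphism $\hat X\to R_1^*\setminus\{0\}$ is a base change of $\varphi$. Consequently $R$ is unramified over $k[R_1]$ at every prime of height at most one. In particular, $F$ is finite and separable over $\Frac k[R_1]$.

\begin{Lemma}\label{lift}
There exist a basis $x_0,\ldots,x_M,y$ of $R_1$ and a $k$-derivation $D$ of $F$ such that $D(y)=1$ and $D(x_i)=0$ for all $i$.
\end{Lemma}
\begin{proof}
The differential of $\varphi$ is injective at the generic point. So (\ref{W}) yields a nonzero section $\delta$ of the last term of the sequence
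$$0\to L^{-1}\to R_1^*\otimes\OO_X\to\varphi^*T_{\PP}\otimes L^{-1}\to0.$$
The image of $\delta$ in $H^1(X,L^{-1})$ is annihilated by the map $H^1(X,L^{-1})\to H^1(X,\OO_X)$ given by multiplication by any $s\in R_1$.

Let $S$ be the zero scheme of a general $s\in R_1$. By Bertini's theorem \cite[Th\'eor\`eme~6.3]{Jo}, $S$ is irreducible because $\dim\varphi(X)\ge2$, and it is smooth on the locus where $\varphi$ is unramified. Being a generically reduced Cartier divisor on a smooth variety, $S$ is reduced. Hence $H^0(S,\OO_S)=k$, and multiplication by $s$ is injective on $H^1(X,L^{-1})$.

It follows that $\delta$ lifts to a nonzero $v\in R_1^*$. Since $\delta$ comes from $T_X\otimes L^{-1}$, the constant vector field $v$ is tangent to the affine cone over $\varphi(X)$ at its general point. Thus $v$ induces a derivation of $k[R_1]$, and this derivation extends to $F$ by separability. Take for $x_0,\ldots,x_M$ a basis of $\ker v$, and choose $y$ with $v(y)=1$.
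\end{proof}

\subsection{}
Put $K=k(x_0,\ldots,x_M)\subset F$. For every power $q>1$ of $p$ we set
$$E_q:=K\cdot F^q,\qquad A^{(q)}:=R\cap E_q.$$
The field $F$ is both separable and purely inseparable over $E_q(y)$. Hence $F=E_q(y)$, and $[F:E_q]$ divides $q$. Since $D$ vanishes on $E_p$ and $D(y)=1$, we have $[F:E_p]=p$.

The field $E_q$ is stable under the action of $k^\times$ defined by the grading, so $A^{(q)}$ is a graded subalgebra of $R$. It contains the $x_i$ and all $q$th powers of elements of $R$. Therefore it is finitely generated, $R$ is finite over it, and its field of fractions is $E_q$. It is normal because $R$ is.

\begin{Lemma}\label{free}
If $[F:E_q]=q$, then $R=\bigoplus_{j=0}^{q-1}A^{(q)}y^j$.
\end{Lemma}
\begin{proof}
Write $A=A^{(q)}$ and $R'=A[y]$. Then $R'$ is a free $A$-module with basis $1,y,\ldots,y^{q-1}$. Let $\mathfrak{q}$ be a prime of height one in $A$. As $A$ contains the $q$th powers of the elements of $R$, the rings $R'_{\mathfrak q}\subseteq R_{\mathfrak q}$ are local, and the extension of their residue fields is purely inseparable. On the other hand, $R'$ contains $k[R_1]$, so $R_{\mathfrak q}$ is unramified over $R'_{\mathfrak q}$. Hence the residue fields coincide, and the maximal ideal of $R'_{\mathfrak q}$ generates that of $R_{\mathfrak q}$. Nakayama's lemma gives $R'_{\mathfrak q}=R_{\mathfrak q}$. Since $A$ is normal and $R'$ is free over $A$, we conclude that $R\subseteq\bigcap_{\mathfrak q}R'_{\mathfrak q}=R'$.
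\end{proof}

\begin{Lemma}\label{cone}
If $[F:E_q]=q$ for all $q$, then $(X,L)\cong(\PP^n,\OO(1))$.
\end{Lemma}
\begin{proof}
The algebras $A^{(q)}$ decrease as $q$ grows. By Lemma~\ref{free}, for $q>i$ we have $\dim A^{(q)}_i=\dim R_i-\dim R_{i-1}$. So $A^{(q)}_i$ is independent of $q>i$, and $R$ is the polynomial ring in $y$ over the graded algebra $A=\bigcap_qA^{(q)}$.

Let $A_+$ be the irrelevant ideal of $A$. The maximal ideal $(A_+,y-1)$ of $R$ is a point of $\hat X$, so $R$ is regular there. Hence $\dim_kA_+/A_+^2=n=\dim A$. This shows that $A$, and with it $R$, is a polynomial ring on homogeneous generators. As $R$ is finite over $k[R_1]$, all these generators have degree $1$.
\end{proof}

\subsection{}\label{finiteq}
By Lemma~\ref{cone} we may assume that there is a power $q>1$ of $p$ with $[F:E_q]=q$ and $[F:E_{pq}]\ne pq$. Since $E_{pq}\subseteq E_q$, these fields are equal. In other words, $E_q=K\cdot E_q^{\,p}$. So $\Omega_{E_q/K}=0$, and the finitely generated extension $E_q/K$ is finite and separable.

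Thus $A=A^{(q)}$, the $x_i$ and $w=y^q$ satisfy the assumptions of Subsection~\ref{setup}, and we adopt the notation introduced there. By Lemma~\ref{free} we have $R=A[y]/(y^q-w)$. In particular $R_1=A_1\oplus ky$, so the $x_i$ form a basis of $A_1$. Since $\hat X$ is smooth, (\ref{fitt}) shows that $\Sigma(dw)$ is empty. Proposition~\ref{key} now has the following consequence.

\begin{Proposition}\label{two}
We have $q=p=2$, and $n$ is odd. No form $\alpha\in\WW$ has an isolated zero on $Y_0^{\rm sm}$. \qed
\end{Proposition}

\subsection{}
It remains to show that $X$ is a quadric. Put $u_i=x_i/x_0$ for $0\le i\le M$. After renumbering we may assume that $u_1,\ldots,u_n$ are \'etale coordinates on a dense open subset $U\subseteq Y_0^{\rm sm}$ on which $x_0\ne0$. Let $\QQ$ be the space of functions on $U$ spanned by $w/x_0^2$ and the products $u_iu_j$ with $0\le i,j\le M$. It contains all polynomials of degree at most $2$ in the $u_i$.

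In characteristic $2$ we have $d(x_ix_j)=x_i\,dx_j-x_j\,dx_i\in\WW_0$. Hence $x_0^2\,df\in\WW$ for every $f\in\QQ$. By Proposition~\ref{two}, no function in $\QQ$ has an isolated critical point on $U$.

\begin{Lemma}\label{odd}
Let $f\in\QQ$ and $z\in U$. The Taylor series of $f$ at $z$ in the variables $u_i-u_i(z)$, $1\le i\le n$, has no terms of odd degree $\ge3$.
\end{Lemma}
\begin{proof}
An affine change of the coordinates $u_1,\ldots,u_n$ does not alter $\QQ$, so we may assume that they vanish at $z$. Subtracting a polynomial of degree at most one, we may also assume that $f$ vanishes to order at least two at $z$. Suppose that the homogeneous component $f_r$ of the Taylor series is nonzero for some odd $r$. After a linear change of coordinates we have $f_r(1,0,\ldots,0)\ne0$. Write $\partial_i=\partial/\partial u_i$. Then the power series $(\partial_1f)(u_1,0,\ldots,0)$ is nonzero and has no constant term.

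Recall that $n$ is odd, and put $h=u_2u_3+u_4u_5+\cdots+u_{n-1}u_n\in\QQ$. For $t\in k$ consider the section
$$s_t\,=\,\big(\partial_1f,\ \partial_2(h+tf),\ \ldots,\ \partial_n(h+tf)\big)$$
of $\OO_U^{\oplus n}$. The components of $s_0$ are $\partial_1f$ and $u_2,\ldots,u_n$ in some order, so $z$ is an isolated zero of $s_0$. By Lemma~\ref{persist}, $s_t$ has an isolated zero for some $t\ne0$. But $\partial_1(h+tf)=t\,\partial_1f$, so for $t\ne0$ the zeros of $s_t$ are the critical points of $h+tf\in\QQ$. This is a contradiction.
\end{proof}

\begin{Lemma}\label{quadric}
We have $M=n$, and $w$ is a quadratic form in $x_0,\ldots,x_n$.
\end{Lemma}
\begin{proof}
Fix $z\in U$ and normalise the coordinates so that $u_1,\ldots,u_n$ vanish at $z$. Suppose that $M>n$. Subtracting from $x_M$ a linear combination of $x_0,\ldots,x_n$, we may assume that $u_M$ vanishes to order at least two at $z$. By Lemma~\ref{odd}, the Taylor series of $u_M$ has only terms of even degree. Then the series of $u_1u_M\in\QQ$ has only terms of odd degree $\ge3$, so it is zero by the same lemma. This gives $x_M=0$, which is absurd. Hence $M=n$.

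Now let $f=w/x_0^2$, with Taylor series $\sum_Ia_Iu^I$ at $z$. For a multi-index $J$, let $\partial^{(J)}$ be the corresponding Hasse derivative with respect to $u_1,\ldots,u_n$. The value of $\partial^{(J)}f$ at a point of $U$ is the $J$th Taylor coefficient of $f$ at that point. Lemma~\ref{odd} holds at every point of $U$, so $\partial^{(J)}f=0$ whenever $|J|$ is odd and at least $3$.

We claim that $a_I=0$ if $|I|\ge3$ and some entry $I_i$ is odd. For $|I|$ odd this is already known. For $|I|$ even, let $J$ be obtained from $I$ by lowering $I_i$ by one. The coefficient of $u_i$ in the Taylor series of $\partial^{(J)}f=0$ is $I_ia_I=a_I$, and the claim follows.

Let $g=\sum_{|I|\le2}a_Iu^I$. By the claim, $d(f-g)=0$. As $k$ is perfect, $f-g=\sigma^2$ for some $\sigma\in k(Y)$. Then $w=x_0^2g+(x_0\sigma)^2$, and $x_0^2g$ is a quadratic form in $x_0,\ldots,x_n$. The element $x_0\sigma$ of $\Frac A$ is homogeneous of degree $1$ and integral over $A$. Since $A$ is normal, it lies in $A_1$, which is spanned by $x_0,\ldots,x_n$. The result follows.
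\end{proof}

\subsection{}
We can now finish the proofs.

\begin{proof}[Proof of Theorem~\ref{main-wahl}]
By Lemma~\ref{quadric}, $\varphi$ maps $X$ into a quadric $Q\subset\PP^{n+1}$ with equation $y^2=G(x_0,\ldots,x_n)$. The ring $R$, and hence $A$, is finite over the polynomial ring $k[x_0,\ldots,x_n]$. If $dG$ vanished at a nonzero point of $\mathbb{A}^{n+1}$, then $dw=dG$ would vanish at the points of $\Spec A$ above it. This is impossible because $\Sigma(dw)$ is empty. Therefore $Q$ is smooth.

So $\varphi\colon X\to Q$ is a finite surjective morphism of smooth varieties which is unramified in codimension one. By purity of the branch locus it is \'etale. A smooth projective rational variety is simply connected \cite[Exp.~XI, Corollaire~1.2]{SGA}, so $\varphi$ is an isomorphism. As $p=2$ and $n$ is odd, we are in case (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Subsection~\ref{wahl}, Theorem~\ref{main-wahl} applies to $(X,\OO_X(1))$. In case (1), $X$ has degree $1$ and is linear. In cases (2) and (3), $X$ has degree $2$ and so is a quadric hypersurface in its linear span. In case (2) the projection from the centre is inseparable of degree at most $2$, which forces $p=2$.
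\end{proof}

\subsection{}
In this last subsection we record some consequences. Call a smooth variety $X\subseteq\PP^N$ {\it exceptional} if it is one of the varieties in the conclusion of Theorem~\ref{main}.

\begin{Corollary}\label{C1}
Let $X\subset\PP^N$ be a smooth projective variety of positive dimension which is not exceptional. Then the following hold:
\begin{itemize}
\item[(1)] the projection of $X$ from any point of $\PP^N$ is generically finite and separable onto its image;
\item[(2)] the dual variety of $X$ is not contained in a hyperplane;
\item[(3)] unless $X$ is a conic, no nonzero vector field on $X$ vanishes, as a section of $T_X$, on a scheme-theoretic hyperplane section of $X$.
\end{itemize}
\end{Corollary}
\begin{proof}
Parts (1) and (2) both say that $X$ is not strange. A vector field as in (3) gives a nonzero section of $T_X(-1)$, so Theorem~\ref{main-wahl} applies.
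\end{proof}

The next statement is the characteristic $p$ form of a theorem of Zak \cite{Za} and L'vovsky \cite{Lv}. Its proof over $\mathbb{C}$ in \cite{Ba} rests on the theorem of Mori--Sumihiro and Wahl. We use the usual deformation argument, with Theorem~\ref{main} in that role.

\begin{Corollary}\label{C2}
Let $X\subset\PP^N$ be a smooth nondegenerate variety of positive dimension and of codimension at least $2$, with normal bundle $\NN$. Suppose that $h^0(X,\NN(-1))=N+1$, and view $\PP^N$ as a hyperplane in $\PP^{N+1}$. Then every variety $Z\subset\PP^{N+1}$ of dimension $\dim X+1$ with $Z\cap\PP^N=X$ as schemes is a cone over $X$.
\end{Corollary}
\begin{proof}
The Euler sequence gives a surjection $\OO_X^{\oplus(N+1)}\to\NN(-1)$. A nonzero vector in the kernel of the induced map $\theta\colon k^{N+1}\to H^0(X,\NN(-1))$ would be a centre of $X$. By Theorem~\ref{main}, $\theta$ is therefore injective, and hence bijective. If $\NN(-2)$ had a nonzero section, its multiples by linear forms would fill $H^0(X,\NN(-1))$. This is impossible, since $\NN(-1)$ is globally generated of rank at least $2$. So $H^0(X,\NN(-r))=0$ for all $r\ge2$.

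Let $t=0$ be the equation of $\PP^N$. Let $Z$ and $Z'$ be two varieties as in the statement, and suppose that their ideal sheaves agree modulo $t^r$ for some $r\ge1$. Lift a local equation of $X$ in $\PP^N$ to a local equation of $Z$, and take its class in $t^r\OO_{Z'}/t^{r+1}\OO_{Z'}\cong\OO_X(-r)$. Since $t$ is not a zero divisor on $Z$ or $Z'$, this defines a section of $\NN(-r)$. It vanishes if and only if the two ideal sheaves agree modulo $t^{r+1}$.

For $a\in k^{N+1}$ let $C_a$ be the cone over $X$ with vertex $(a:1)$. It has equations $f(x-at)$, where $f$ runs through the ideal of $X$. So the section of $\NN(-1)$ comparing $C_a$ with $C_0$ is $-\theta(a)$. As $\theta$ is surjective, $Z$ agrees with some $C_a$ modulo $t^2$. By the vanishing above, they then agree modulo every power of $t$. Hence they coincide in a neighbourhood of $X$, and $Z=C_a$.
\end{proof}

\begin{Remark}\label{sharp}
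Let $X$ be the hypersurface (\ref{example}) with $f$ general. The differentials of the forms of degree $q$ generate $\Omega_{\PP^n}(q)$, so the zero scheme of $df$ is finite of length $c(n,q)$. By (\ref{fitt}) we get $\tau(X)=q\cdot c(n,q)$. Since $d_v=q$, equality holds in Theorem~\ref{main-sing}.
\end{Remark}

\begin{Remark}
In Theorem~\ref{main} it is not enough to assume that $X$ is smooth away from its centre, even if cones are excluded. The plane curve $x_0^py^p=x_1^{2p}+x_0^{2p-1}x_1$ is strange, and its only singular point is its centre $(0:0:1)$.
\end{Remark}

\begin{Remark}
Over $\mathbb{C}$, Wahl's theorem holds for every ample line bundle. Our argument needs enough sections of $L$ to produce the forms in $\WW_0$, and it uses the assumption on ramification in Lemma~\ref{free}. We do not know whether Theorem~\ref{main-wahl} remains true when $L$ is only assumed to be ample.
\end{Remark}

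\begin{thebibliography}{SGA1}

\bibitem[B\u{a}]{Ba} L.~B\u{a}descu, {\it Special chapters of projective geometry}, Rend. Sem. Mat. Fis. Milano {\bf 69} (1999), 239--326.

\bibitem[BH]{BH} V.~Bayer and A.~Hefez, {\it Strange curves}, Comm. Algebra {\bf 19} (1991), 3041--3059.

\bibitem[FS]{FS} O.~Fujino and H.~Sato, {\it Characteristic-free characterizations of projective space for smooth toric varieties}, preprint, arXiv:2609.03282.

\bibitem[Fu]{Fu} K.~Furukawa, {\it Cohomological characterization of hyperquadrics of odd dimensions in characteristic two}, Math. Z. {\bf 278} (2014), 119--130; arXiv:1304.1634.

\bibitem[Jo]{Jo} J.-P.~Jouanolou, {\it Th\'eor\`emes de Bertini et applications}, Progr. Math. {\bf 42}, Birkh\"auser, 1983.

\bibitem[Ka]{Ka} N.~Katz, {\it Pinceaux de Lefschetz: th\'eor\`eme d'existence}, SGA~7~II, Exp.~XVII, Lecture Notes in Math. {\bf 340}, Springer, 1973.

\bibitem[KP]{KP} S.~Kleiman and R.~Piene, {\it On the inseparability of the Gauss map}, in: Enumerative algebraic geometry (Copenhagen, 1989), Contemp. Math. {\bf 123}, Amer. Math. Soc., 1991, 107--129.

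\bibitem[Ll]{Ll} E.~Lluis, {\it Variedades algebraicas con ciertas condiciones en sus tangentes}, Bol. Soc. Mat. Mexicana (2) {\bf 7} (1962), 47--56.

\bibitem[Lv]{Lv} S.~L'vovsky, {\it Extensions of projective varieties and deformations, I, II}, Michigan Math. J. {\bf 39} (1992), 41--51, 65--70.

\bibitem[Mo]{Mo} S.~Mori, {\it Projective manifolds with ample tangent bundles}, Ann. of Math. (2) {\bf 110} (1979), 593--606.

\bibitem[MS]{MS} S.~Mori and H.~Sumihiro, {\it On Hartshorne's conjecture}, J. Math. Kyoto Univ. {\bf 18} (1978), 523--533.

\bibitem[Sa]{Sa} P.~Samuel, {\it Lectures on old and new results on algebraic curves}, Tata Institute of Fundamental Research, Bombay, 1966.

\bibitem[SGA1]{SGA} A.~Grothendieck, {\it Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. {\bf 224}, Springer, 1971.

\bibitem[Wa]{Wa} J.~Wahl, {\it A cohomological characterization of $\mathbb{P}^n$}, Invent. Math. {\bf 72} (1983), 315--322.

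\bibitem[Za]{Za} F.~L.~Zak, {\it Some properties of dual varieties and their applications in projective geometry}, in: Algebraic geometry (Chicago, 1989), Lecture Notes in Math. {\bf 1479}, Springer, 1991, 273--280.

\end{thebibliography}

\end{document}
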